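\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Nor}{\operatorname{N}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
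\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sP}{\mathsf{P}}

\title[A Jordan theorem for topological full groups]
{A Jordan theorem and maximal subgroups for \\
topological full groups of minimal subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a subgroup of the topological full group of an infinite
minimal subshift contains the commutator subgroup if and only if it
preserves no nontrivial closed equivalence relation and all its finite
index subgroups are transitive on every orbit of the shift.
In particular, the commutator subgroup, which is a finitely generated
simple amenable group, has no proper subgroup with the same orbits on
pairs of points.
We deduce an O'Nan--Scott theorem for this simple group: every maximal
subgroup is the stabilizer of a closed set, the stabilizer of a closed
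equivalence relation, or the normalizer of a minimal open subgroupoid.
The subgroupoid is either AF or comes from another minimal $\Z$ action.
The proof uses random walks to produce first high transitivity, then an
involution, and finally local alternating groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be the shift on an infinite minimal subshift $X$ over a finite
alphabet, and let $\cG:=X\rtimes_\phi\Z$.
The topological full group $\sF(\cG)$ consists of the homeomorphisms of
$X$ that are locally powers of $\phi$ \cite{GPS}.
Its commutator subgroup $\sD(\cG)$ is infinite, simple and finitely
generated \cite{Ma06}, and both groups are amenable \cite{JM}.
In many respects they resemble a finite symmetric group and its
alternating subgroup.

Grigorchuk and Vorobets \cite{GV} proposed to follow this resemblance as
far as a description of all maximal subgroups.
They treated stabilizers of closed sets and of clopen partitions.
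They also singled out the topologically primitive subgroups, which act
minimally and preserve no nontrivial partition into closed sets, as the
counterpart of the groups in the O'Nan--Scott theorem.
Matui \cite{Ma26a} constructed maximal subgroups from factor maps and from
subgroupoids, and showed that $\sD(\cG)$ has topologically primitive ones.
Further constructions appear in \cite{Ma26b,Ma26c}.

These constructions begin with a subgroup that visibly contains many
elements of small support.
To show that nothing has been missed, one has to deal with a subgroup about
which one only knows that it preserves no structure.
This is the hard part already for finite groups.
Jordan's theorem says that a primitive group containing a $3$-cycle
contains the alternating group.
Without the $3$-cycle, the same conclusion for $6$-transitive groups is
known only through the classification of finite simple groups
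(see \cite{DM}).
Our main result is a Jordan theorem in which no special element is assumed.

We call an orbit of $\phi$ a \emph{line}.
A subgroup $H\subset\sF(\cG)$ is said to be \emph{$k$-transitive} if,
given distinct points $x_1,\dots,x_k$ and distinct points $y_1,\dots,y_k$
with $y_i$ on the line of $x_i$, some $h\in H$ satisfies $hx_i=y_i$ for
all $i$.
\emph{Transitive} means $1$-transitive.
The trivial equivalence relations on $X$ are the diagonal and $X\times X$.

\begin{maintheorem}\label{intro:Jordan}
For a subgroup $H\subset\sF(\cG)$, the following are equivalent.
\begin{enumerate}
\item $H$ contains $\sD(\cG)$.
\item $H$ is $2$-transitive.
\item Every finite index subgroup of $H$ is transitive, and $H$ preserves
no nontrivial closed equivalence relation on $X$.
\end{enumerate}
\end{maintheorem}

Thus a subset of $\sD(\cG)$ can fail to generate only because of a
quotient of $X$ or a subgroupoid of $\cG$.
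We write $\Nor(\Gamma,S)$ for the normalizer of $S$ in $\Gamma$.
Subgroupoids are always assumed to be open and to have unit space $X$.

\begin{maintheorem}\label{intro:maximal}
Let $\Gamma$ be a group with $\sD(\cG)\subset\Gamma\subset\sF(\cG)$, and
let $M$ be a maximal subgroup of $\Gamma$ which does not contain $\sD(\cG)$.
Then exactly one of the following holds.
\begin{enumerate}
\item $M$ is the stabilizer of a nonempty proper closed subset of $X$.
\item $M$ acts minimally and is the stabilizer of a nontrivial closed
equivalence relation on $X$.
\item $M=\Nor(\Gamma,\sD(\cK))$ for a unique minimal subgroupoid
$\cK\subsetneq\cG$.
In this case $M$ is topologically primitive, and $\cK$ is either AF or the
groupoid of a minimal homeomorphism belonging to $\sF(\cG)$.
\end{enumerate}
\end{maintheorem}

For the simple group $\Gamma=\sD(\cG)$, this covers every maximal subgroup.
There are therefore no analogues of the affine and projective groups, and
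the subgroupoid normalizers of the kind found in \cite{Ma26a} are the only
topologically primitive maximal subgroups.
Corollary~\ref{cor:primitive} specifies which subgroupoids occur.
We do not determine which equivalence relations occur in (2), and we do not
treat Cantor minimal systems other than subshifts.

The proof of Theorem~\ref{intro:Jordan} reduces to subgroups of the kernel
of the index map, and then has three stages.
First, a random walk on $H$ moves the points of $X$ like martingales, and
(3) makes distinct points uncorrelated.
A discrete form of the Alexandrov--Bakelman--Pucci maximum principle, as in
\cite{La,KT}, turns this into $k$-transitivity for every $k$.
Secondly, we find an involution in $H$ by comparing two entropy estimates.
The lower estimate applies the entropy method of \cite{EK,BDKY} to an
asymptotic pair.
The upper estimate combines a displacement bound, used for full groups by
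Matte Bon \cite{MB}, with the odd order theorem.
Thirdly, the involution and a random conjugate generate a dihedral group
whose orbits are mostly short.
This yields elements of small support.
We shrink their supports by commutators, following Bochert's classical idea
and its random version in \cite{BBS}, until local alternating groups appear.

Section~\ref{sec:prelim} contains preliminaries.
High transitivity is proved in Section~\ref{sec:transitive}.
Section~\ref{sec:pairs} gives estimates for random walks on pairs of points,
which are used in Section~\ref{sec:involution} to obtain the involution and
in Section~\ref{sec:local} to obtain $\sD(\cG)$.
The main theorems are deduced in Section~\ref{sec:maximal}.

\section{Preliminaries}\label{sec:prelim}

We abbreviate $\sF(\cG)$ and $\sD(\cG)$ to $\sF$ and $\sD$.
The letters $c$ and $C$ denote positive constants, which may change from
line to line and may depend on the subshift and on the random walk under
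consideration.

\subsection{Full groups and invariant measures}

For $g\in\sF$ write $gx=\phi^{n_g(x)}x$, and call $\max|n_g|$ the
\emph{range} of $g$.
A line with a base point is identified with $\Z$, so that it has intervals
and half-lines.
The fixed point set $\Fix g$ and its complement $\supp g$ are clopen.
An element lies in the kernel of the index map $I:\sF\to\Z$ if and only if
it moves equally many points into and out of each half-line
\cite[Section 5]{GPS}.

We write $H_\Phi$ for the pointwise stabilizer of $\Phi\subset X$ in $H$.
By compactness, a transitive group contains a finite set $S$ with
$\phi x\in Sx$ for all $x$.
In particular, it contains a finitely generated transitive subgroup.

A multisection $\mathbf u$ of degree five consists of disjoint nonempty
clopen sets $U_0,\dots,U_4$ and homeomorphisms $U_0\to U_i$ that are
locally powers of $\phi$.
Its support is $\bigcup U_i$.
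The even permutations of the five sets form a subgroup $\sA(\mathbf u)$ of
$\sF$, isomorphic to the alternating group $\sA_5$.
The restriction to a clopen set $P\subset U_0$ is written $\mathbf u|P$.
The groups $\sA(\mathbf u)$ generate $\sD$; see \cite{Ne} and
\cite[Theorem 2.17]{Ma26a}.

Let $M(\phi)$ be the set of $\phi$-invariant probability measures on $X$.
The group $\sF$ acts diagonally on $X^k$, while $\Z^k$ acts minimally on
$X^k$ by a separate power of $\phi$ in each coordinate.
We call a finite $\Z^k$-invariant measure \emph{split}.
Split measures are $\sF$-invariant, and they are mixtures of products of
ergodic elements of $M(\phi)$.
A subset of $X^k$ is \emph{null} if every split measure vanishes on it.
For example, the diagonal of $X^2$ is null.

\begin{lemma}\label{lem:measure}
Let $U\subset X^k$ be a nonempty open set.
Suppose that a subgroup $K\subset\sF$ preserves $U$ and acts transitively
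on the intersection of $U$ with each $\Z^k$-orbit.
Then every finite $K$-invariant measure on $U$ is the restriction of a
split measure.
\end{lemma}

\begin{proof}
The measure is invariant under the restriction to $U$ of the orbit relation
of $\Z^k$, so it extends to a $\Z^k$-invariant measure.
The extension is finite because finitely many translates of $U$ cover $X^k$.
\end{proof}

\subsection{Finitely generated subgroups}

For a finitely generated $K\subset\sF$, let $X_K$ be the set of points
whose $K$-orbit is infinite.
For cyclic groups, compare the following lemma with \cite{Re}.

\begin{lemma}\label{lem:fg}
Let $K$ be generated by finitely many elements of range at most $r$.
\begin{enumerate}
\item All lines contain the same finite number of infinite $K$-orbits, and
each of these meets every interval of $r$ points in its line.
\item The set $X_K$ is clopen, and it is empty if and only if $K$ is finite.
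\item For every $j\in\Z$, the set $\{x\mid\phi^jx\in Kx\}$ is clopen.
\end{enumerate}
In particular, the stabilizer of a half-line in $\sF$ is locally finite.
\end{lemma}

\begin{proof}
Join $x$ to $sx$ for each generator $s$.
If $J$ is an interval with at least $2r$ points, call a component of the
graph induced on $J$ \emph{crossing} if it meets both the first $r$ and the
last $r$ points of $J$.
For $J\subset J'$, each crossing component of $J'$ contains one of $J$.
Let $m$ be the least number of crossing components of any interval.
By minimality, there is $L$ such that every interval with at least $L$
points contains a copy of a minimizing interval, and so has exactly $m$
crossing components.
For two such intervals $J\subset J'$, inclusion is then a bijection between
their crossing components.

In each line, these components therefore assemble into $m$ distinct orbits,
each unbounded in both directions.
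An orbit of diameter greater than $L$ contains a crossing component of an
interval with $L$ points, and so is one of them.
This proves (1) and shows that $X_K$ is clopen.
If $X_K=\emptyset$, the finitely generated group $K$ has orbits of bounded
size and is finite.
Finally, a point of $X_K$ lies in a crossing component of any interval
containing its $(L+r)$-neighborhood.
Hence whether $\phi^jx\in Kx$ is decided in an interval of bounded length,
which gives (3).
\end{proof}

\subsection{Harmonic coordinates}

Let $\mu$ be a symmetric probability measure on $\Ker I$ with finite
support $S$, such that $1\in S$ and $\phi x\in Sx$ for all $x$.
Let $r$ be the largest range of an element of $S$.
The random walk is $g_n:=s_n\cdots s_1$, where the $s_i$ are independent
with law $\mu$.
The induced Markov operators are denoted by $\sP$.

\begin{lemma}\label{lem:harmonic}
Every line carries a function $u$ with $\sP u=u$ such that the following hold.
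\begin{enumerate}
\item For each $g\in\sF$, the function $b(g,x):=u(gx)-u(x)$ is continuous
on $X$.
\item $u(\phi^nx)-u(x)\geq cn-C$ for all $x\in X$ and $n\geq0$.
\item For each $g\in\Ker I$, the sums of $b(g,\cdot)$ over intervals are
bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard a line as a network with conductances
$\kappa(i,j):=\mu\{s\mid si=j\}$.
We have $\kappa(i,i+1)\geq c$.
For harmonic $u$, the flux
$\Theta:=\sum_{i\leq l<j}\kappa(i,j)(u(j)-u(i))$ does not depend on $l$.
A unit current between $(-\infty,-N]$ and $[N,\infty)$ carries at most one
unit through each edge, so its potential is $C$-Lipschitz.
Letting $N\to\infty$ gives a $C$-Lipschitz harmonic function of flux one.

For any Lipschitz harmonic $u$, summation by parts gives
\[
\frac12\sum_{i,j\in[l,l']}\kappa(i,j)(u(j)-u(i))^2
=\Theta\cdot(u(l')-u(l))+O(\delta_l^2+\delta_{l'}^2),
\]
where $\delta_l$ is the oscillation of $u$ on $[l-r,l+r]$.
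If $\Theta=1$, the edges over each cut have energy at least $c$, and (2)
follows.
If $\Theta=0$, the total energy is finite.
Then $\delta_l\to0$ at both ends, so the energy is zero.
The function of flux one is thus unique up to a constant, and (1) follows
from uniqueness and compactness.
For (3), the sum over $J$ equals $\sum_{gJ}u-\sum_Ju$, and near each end of
$J$ equally many points enter and leave.
\end{proof}

We call $\mu$ \emph{admissible} if, in addition, the vector
$(b(s,x))_{s\in S}$ is nonzero for every $x$.
Convolution powers of $\mu$ have the same $u$ up to scaling, and by (2)
all large powers are admissible.
For $z=(z_1,\dots,z_k)\in X^k$, put $b(g,z):=(b(g,z_i))_i\in\R^k$ and define
the covariance matrix
\[
a(z):=\sum_{s\in S}\mu(s)\,b(s,z)b(s,z)^t.
\]
For admissible $\mu$, Lemma~\ref{lem:harmonic} gives
\begin{equation}\label{eq:covariance}
c\leq a_{ii}\leq C,\qquad
\int a_{ij}\,d\lambda=0\quad\text{for $i\neq j$ and $\lambda$ split}.
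\end{equation}
Along the walk of a single point, $u$ is a martingale with bounded
increments and with variance bounded below.
For the walk started at $i\in[1,L]$, we have the following.
\begin{itemize}
\item[(W1)] It reaches $[L,\infty)$ before $(-\infty,0]$ with probability at
most $Ci/L$, and at least $ci/L$ if $i\geq C$.
\item[(W2)] It leaves $[1,L)$ in expected time at most $CiL$.
\item[(W3)] Its expected number of visits to any given point before
reaching $(-\infty,0]$ is at most $Ci$.
\end{itemize}
The first two follow from optional stopping.
The third follows from reversibility, because the effective resistance from
$i$ to $(-\infty,0]$ is at most $Ci$.
The walk on a line is recurrent.

\subsection{A maximum principle}

Let $\mu$ be admissible.
For $\ep>0$, let $Q_\ep\subset X^k$ be the set where all eigenvalues of $a$
are at least $\ep$.
On a $\Z^k$-orbit with base point $o$, put $U(z):=(u(z_i)-u(o_i))_i$.
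For a subset $Y$ of this orbit, write
$Y_\rho:=\{z\in Y\mid\|U(z)\|_\infty\leq\rho\}$.
The next proof is the usual Alexandrov argument \cite{La,KT}, carried out
inside $Y$.

\begin{lemma}\label{lem:ABP}
Let $Y$ be an $S$-invariant subset of a $\Z^k$-orbit and let $\rho\geq1$.
For $z\in Y$, let $v(z)$ be the expected number of visits to $Q_\ep$ made by
the walk from $z$ before it leaves $Y_\rho$.
Then $\max v\leq C\rho\,(\#Y_\rho)^{1/k}$, where $C$ depends only on $\mu$,
$k$ and $\ep$.
\end{lemma}

\begin{proof}
Let $p\in\R^k$ satisfy $|p|<c\rho^{-1}\max v$, and maximize $v-p\cdot U$
over $SY_\rho$.
Since $v$ vanishes off $Y_\rho$, all maximizers lie in $Y_\rho$.
The function is harmonic on $Y_\rho\setminus Q_\ep$, so the neighbors of a
maximizer outside $Q_\ep$ are again maximizers.
All orbits of $\langle S\rangle$ are infinite, and hence some maximizer $z$
lies in $Q_\ep$.
The numbers $v(sz)-v(z)-p\cdot b(s,z)$ are nonpositive and have
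$\mu$-average $-1$, so they are bounded.
Since $z\in Q_\ep$, the vectors $p$ leading to the same $z$ form a set of
bounded diameter.
Comparing volumes gives $(\rho^{-1}\max v)^k\leq C\#Y_\rho$.
\end{proof}

\begin{corollary}\label{cor:ABP}
If $Z\subset X^k$ is closed, $S$-invariant and null, and $\lambda$ is an
$S$-invariant probability measure on $Z$, then $\det a=0$ almost everywhere
for $\lambda$.
\end{corollary}

\begin{proof}
Suppose that $\lambda(Q_\ep)>0$.
Start the walk at a point $o$ with law $\lambda$, and let $Y$ be the
intersection of $Z$ with the $\Z^k$-orbit of $o$.
For small $\delta>0$, Doob's inequality shows that the walk leaves $Y_\rho$
within $\delta\rho^2$ steps with probability at most $\lambda(Q_\ep)/2$.
By stationarity, $v(o)\geq c\rho^2$ for some $o$.
Lemma~\ref{lem:ABP} then gives $\#Y_\rho\geq c\rho^k$.
Thus $Z$ fills a fixed proportion of arbitrarily large cubes in
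$\Z^k$-orbits.
A limit of the uniform measures on these cubes is split and gives positive
mass to the closed set $Z$, a contradiction.
\end{proof}

\section{High transitivity}\label{sec:transitive}

In this section we pass from condition (3) of Theorem~\ref{intro:Jordan} to
$k$-transitivity for all $k$.
The main point is Proposition~\ref{prop:stabilizer}, which provides infinite
finitely generated subgroups fixing a point.

\begin{setting}\label{set:transitive}
Until Proposition~\ref{prop:relation} inclusive, $H$ is a subgroup of
$\Ker I$ all of whose finite index subgroups are transitive.
All random walks are supported in $H$.
\end{setting}

\begin{lemma}\label{lem:ergodic}
The group $H$ acts ergodically on every finite product of ergodic measures
from $M(\phi)$.
\end{lemma}

\begin{proof}
It suffices to prove weak mixing for each ergodic $\nu$, namely that every
finite-dimensional $H$-invariant subspace of $L^2(\nu)$ consists of constants.
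An amenable group of unitary matrices is virtually solvable \cite{Ti}, and
hence virtually abelian because its closure is compact.
So the subspace is spanned by eigenfunctions of a finite index subgroup $H'$.
Let $\chi$ be the character of one of them.
For some $x$ we have $H'_x\subset\Ker\chi$.
Since $H'$ has a finitely generated transitive subgroup, $\chi(H')$ is
finitely generated.
If it were nontrivial, it would have a proper subgroup of finite index,
whose preimage would contain $H'_x$ and would not be transitive.
Hence $\chi$ is trivial, and the eigenfunction is constant because $H'$ is
transitive.
\end{proof}

\begin{lemma}\label{lem:nondegenerate}
There is an admissible $\mu$ for which $\det a$ does not vanish identically
on $X^2$.
\end{lemma}

\begin{proof}
Suppose not.
Let $\mu$ be admissible and put $K:=\langle S\rangle$.
Applying the assumption to all powers of $\mu$, we find that
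$b(g,x)=\beta(g)f(x)$ for $g\in K$, where $f$ is continuous and nowhere zero
and $\beta$ is not identically zero.
The identity $b(hg,x)=b(h,gx)+b(g,x)$ shows that $f(gx)/f(x)$ does not depend
on $x$.
Hence $K$ preserves the partition of $X$ by the sign of $f$.
Both parts are nonempty by Lemma~\ref{lem:harmonic} (3).

Fix $x_0$ and $h_n\in K$ with $h_nx_0=\phi^nx_0$.
Then $n_{h_n}(x)$ tends to $+\infty$ on one part and to $-\infty$ on the other.
The partition is therefore unchanged if we pass to an admissible measure
with larger support.
So it is preserved by $H$, and a subgroup of index at most two is not
transitive, a contradiction.
\end{proof}

\begin{proposition}\label{prop:stabilizer}
No point stabilizer $H_x$ is locally finite.
\end{proposition}

\begin{proof}
Suppose that $H_x$ is an increasing union of finite groups $K_m$.
By Lemma~\ref{lem:nondegenerate}, we can fix $\mu$ and $\ep$ such that
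$Q_\ep\subset X^2$ has nonempty interior.
Let $\delta>0$ be small.
The constants below do not depend on $\delta$.

We first construct, for each large $\rho$, an $H$-invariant subset $Y$ of a
based $\Z^2$-orbit with $\#Y_\rho=\delta\rho^2+O(\rho)$.
Fix a half-line $A$, and choose $h_i\in H$ with $h_ix=\phi^ix$.
Put
\[
Y^m:=\{(\phi^ix,y)\mid i\in\Z,\ y\in h_iK_mA\}.
\]
Given $h\in H$ and $i\in\Z$, the element $h$ maps the $i$-th column of $Y^m$
onto a column of $Y^m$ for all large $m$.
Each column differs from $A$ by a finite set.
As the base point $(x,y)$ moves along the line containing $A$, the number
$\#Y^m_\rho$ therefore passes from $0$ to at least $c\rho^2$, in steps of
size $O(\rho)$.
Choose a base point at which it is $\delta\rho^2+O(\rho)$.
A subsequential limit of the base points and of the corresponding subsets of
$\Z^2$, as $m\to\infty$, gives $Y$.

Now let $\rho\to\infty$, and let $\omega$ be a subsequential vague limit of
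the measures
\[
\rho^{-2}\sum_{z\in Y}\delta_{(U(z)/\rho,\,z)}
\]
on $\R^2\times X^2$.
Its projection $\bar\omega$ to $\R^2$ has bounded density, and
$\bar\omega([-1,1]^2)=\delta$.
For $0\leq\psi\in C_c(\R^2)$, the projection of $\psi\omega$ to $X^2$ is
$H$-invariant.
It is dominated by the split measure obtained by using the whole
$\Z^2$-orbits in place of the sets $Y$.
Its density with respect to that measure is $H$-invariant, and hence
$\Z^2$-invariant by Lemma~\ref{lem:ergodic}.
So the projection of $\psi\omega$ is split.
By minimality of the $\Z^2$ action, it follows that
\begin{equation}\label{eq:good}
\#(Y_\rho\cap Q_\ep)\geq c\delta\rho^2
\end{equation}
for large $\rho$ in the subsequence.

For $\psi\in C_c^\infty(\R^2)$, invariance of $Y$, symmetry of $\mu$ and
harmonicity of $u$ give
\[
\sum_{z\in Y}\sum_{s\in S}\mu(s)\,b(s,z)
\bigl(\psi(U(sz)/\rho)-\psi(U(z)/\rho)\bigr)=0.
\]
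Dividing by $\rho$ and using Taylor's formula, we obtain
$\int a\nabla\psi\,d\omega=0$.
The off-diagonal entries contribute nothing by \eqref{eq:covariance}.
Hence, for $i=1,2$, the projection of $a_{ii}\omega$ to $\R^2$ is invariant
under translation in the $i$-th direction.
Both projections are comparable to $\bar\omega$, and so
$\bar\omega([-2,2]^2)\leq C\delta$.
Thus $\#Y_{2\rho}\leq C\delta\rho^2$ for large $\rho$ in the subsequence.

Let $v$ be the function of Lemma~\ref{lem:ABP} for $Y_{2\rho}$.
The walk from a point of $Y_\rho$ needs expected time at least $c\rho^2$ to
leave $Y_{2\rho}$.
Reversibility and \eqref{eq:good} give $\sum_zv(z)\geq c\delta\rho^4$, and
hence $\max v\geq c\rho^2$.
But Lemma~\ref{lem:ABP} gives $\max v\leq C\delta^{1/2}\rho^2$.
This is impossible for small $\delta$.
\end{proof}

For a finite set $\Phi\subset X$, let $V_\Phi$ be the union of the sets $X_K$
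over all finitely generated $K\subset H_\Phi$.
Such a $K$ fixes a neighborhood of $\Phi$ pointwise.
Therefore
\[
V^k:=\{(x_1,\dots,x_k,y)\mid y\in V_{\{x_1,\dots,x_k\}}\}
\]
is an open $H$-invariant subset of $X^{k+1}$.

\begin{lemma}\label{lem:giant}
Let $\Phi$ be a finite set which $H$ can move into every nonempty open set.
Then $X\setminus V_\Phi$ is null, and $H_\Phi$ acts transitively on the
intersection of $V_\Phi$ with each line.
\end{lemma}

\begin{proof}
Let $\nu\in M(\phi)$ be ergodic.
The set $V^1$ is nonempty by Proposition~\ref{prop:stabilizer}, so it has
full measure for $\nu\times\nu$ by Lemma~\ref{lem:ergodic}.
The function $x\mapsto\nu(V_x)$ is lower semicontinuous and $H$-invariant,
and so it equals one everywhere.
By compactness of $M(\phi)$, for every $x$ and $\ep>0$ there is a finitely
generated $K\subset H_x$ with
\begin{equation}\label{eq:large}
\nu'(X_K)>1-\ep\qquad\text{for all }\nu'\in M(\phi).
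\end{equation}

We claim that some point stabilizer acts transitively on some line.
Let $\delta(x,x',y)$ be the upper density of $H_xy\,\triangle\,H_{x'}y$ in
the line of $y$.
This function is $H$-invariant, and so it is constant almost everywhere for
$\nu^3$.
A group $K$ as in \eqref{eq:large} fixes a nonempty open set $W$ pointwise.
For $x\in W$, the set $H_xy\cap X_K$ is a union of some of the finitely many
infinite $K$-orbits in the line of $y$.
Hence $\delta\leq\ep$ on a set of positive measure.
It follows that $\delta=0$ almost everywhere.

For almost every $(x,x',y)$, all orbits of $H_x$ and $H_{x'}$ in the line of
$y$ have positive lower density, and $\delta(x,x',\cdot)$ vanishes on this line.
The two groups then have the same orbits there.
For a suitable line, the partition into $H_x$-orbits is thus the same for
almost all $x$, and so is $H$-invariant.
Its classes are permuted transitively, so they have the same positive lower
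density and are finite in number.
By Setting~\ref{set:transitive} there is only one class, proving the claim.

Let $H_x$ be such a stabilizer, and take $K\subset H_x$ as in \eqref{eq:large}.
Finitely many elements of $H_x$ connect all points of a given interval in
that line.
By minimality, they also connect all points of some interval of the same
length in every line.
By Lemma~\ref{lem:fg}, there is therefore a finitely generated $K'$ with
$K\subset K'\subset H_x$ such that the intersection of $X_K$ with each line
lies in a single $K'$-orbit.
Since $K'$ fixes an open set, $hK'h^{-1}\subset H_\Phi$ for some $h\in H$.
Then $hX_K\subset V_\Phi$, and so $X\setminus V_\Phi$ is null.
Moreover, the intersection of $hX_K$ with each line lies in one
$H_\Phi$-orbit.
If $\ep<1/n$, it contains an interval of $n$ points.
It then meets every infinite orbit in that line of every subgroup generated
by finitely many elements of range at most $n$.
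Since $n$ is arbitrary, transitivity follows.
\end{proof}

\begin{proposition}\label{prop:relation}
The set $E$ of pairs whose $H$-orbit is not dense in $X^2$ is a closed
equivalence relation different from $X^2$.
If $E$ is the diagonal, then $H$ is $2$-transitive.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:giant}, the complement of $V^1$ is null, and $H$ acts
transitively on the intersection of $V^1$ with each $\Z^2$-orbit.
Hence $E=X^2\setminus V^1$.
All the assertions follow, except for the transitivity of the relation $E$.

Suppose that $(x,y),(y,z)\in E$ and $(x,z)\notin E$.
The closure of the $H$-orbit of $(x,y,z)$ projects onto $X^2$ in the first
and third coordinates.
By amenability it carries an $H$-invariant measure projecting to
$\nu\times\nu$, where $\nu\in M(\phi)$.
Take $\mu$ as in Lemma~\ref{lem:nondegenerate}.
The other two marginals on $X^2$ are carried by $E$.
By Corollary~\ref{cor:ABP}, for almost every triple the three nonzero vectors
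$(b(s,\cdot))_{s\in S}$ are proportional.
Thus $\det a=0$ almost everywhere for $\nu\times\nu$, contrary to the choice
of $\mu$.
\end{proof}

From now on we use the fact that $X$ is a subshift.
The \emph{depth} of a pair is
\[
\dep(x,y):=\inf\{|i|\mid x_i\neq y_i\}.
\]
Given an admissible $\mu$, fix $m_0\geq r$ such that $\dep(x,\phi x)\leq m_0$
for all $x$, and such that each $n_s(x)$, $s\in S$, depends only on the
letters $x_i$ with $|i|\leq m_0$.
Put
\[
B:=\{z\in X^2\mid\dep(z)\leq m_0\}.
\]
This is a nonempty clopen set disjoint from the diagonal.
We call an orbit of $\phi\times\phi$ a \emph{track}.
We will use two observations repeatedly.
\begin{itemize}
\item[(B1)] If $z\notin B$, every $s\in S$ moves the two coordinates of $z$
by the same power of $\phi$.
So the walk stays on its track until it reaches $B$.
Also, a pair $z$ of distinct points can be moved along its track into $B$ by
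a word of length at most $\dep(z)$.
\item[(B2)] By minimality, every point of a $\Z^2$-orbit is at bounded
distance from $B$.
Two points of $B$ at distance $n$ are thus joined by a chain in $B$ with at
most $Cn$ bounded steps, at bounded distance from the segment between them.
In a $2$-transitive group, finitely many elements suffice to perform all
such steps, by compactness.
\end{itemize}

\begin{proposition}\label{prop:high}
Every $2$-transitive subgroup of $\Ker I$ contains a finitely generated
subgroup which is $k$-transitive for all $k$.
\end{proposition}

\begin{proof}
By (B1) and (B2), it contains a finitely generated $2$-transitive subgroup $H$.
This group acts faithfully and primitively on every line, so its nontrivial
normal subgroups are transitive.
Thus $H$ satisfies Setting~\ref{set:transitive}.
Let $\mu$ be admissible with $\langle S\rangle=H$.

Assume that $H$ is $k$-transitive, where $k\geq2$.
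Lemma~\ref{lem:giant} applies to all $\Phi$ with $\#\Phi\leq k$.
It shows that $V_\Phi=X\setminus\Phi$ when $\#\Phi<k$, that the complement of
$V^k$ is null, and that every tuple of distinct points in $V^k$ has a dense
orbit.
To prove $(k+1)$-transitivity, it remains to show that $V^k$ contains every
tuple of distinct points.

Suppose that such a tuple $z$ is not in $V^k$.
Its orbit closure $Z$ is null, and projects onto the first $k$ coordinates.
By amenability and Lemma~\ref{lem:ergodic}, $Z$ carries an ergodic
$H$-invariant measure $\lambda$ projecting to $\nu^k$, with $\nu$ ergodic.

We claim that $Z$ contains no tuple $(x_1,\dots,x_k,x_i)$ with
$x_1,\dots,x_k$ distinct.
Indeed, take $j\neq i$ and exchange the $j$-th and last coordinates.
The new tuple lies in $V^k$, since its first $k$ coordinates form a set of
$k-1$ points not containing $x_j$.
As $V^k$ is open, the same exchange would take some tuple in the orbit of $z$
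into $V^k$.
That orbit would then be dense, which proves the claim.

Consequently, the marginals of $\lambda$ on $X^2$ vanish on the diagonal.
They are split by Lemma~\ref{lem:measure}, so $\int a\,d\lambda$ is
invertible by \eqref{eq:covariance}.
The covariance matrix for $\mu^{*n}$ is $a_n=\sum_{t<n}\sP^ta$, and
$a_n/n\to\int a\,d\lambda$ in $L^2(\lambda)$ by the mean ergodic theorem.
But Corollary~\ref{cor:ABP} gives $\det a_n=0$ almost everywhere for all $n$,
a contradiction.
\end{proof}

\section{Random walks on pairs}\label{sec:pairs}

For a $2$-transitive group, the orbit of a pair looks like a planar lattice,
formed by $B$, with pieces of tracks attached.
We need to know that the walk does not spend much time deep inside these
pieces.

\begin{setting}\label{set:high}
In Sections~\ref{sec:pairs}--\ref{sec:local}, $H\subset\Ker I$ is finitely
generated and $k$-transitive for all $k$, and $\mu$ is admissible with
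$\langle S\rangle=H$.
For a large integer $R$, put $\theta:=1-R^{-2}$.
Let $T$ be independent of the walk, with $\PP(T=n)=R^{-2}\theta^n$ for $n\geq0$.
\end{setting}

We write $\Ent$ for Shannon entropy, and note that $\Ent(T)\leq C\log R$.
The following is a form of the inequality used in \cite{EK,BDKY}.

\begin{lemma}\label{lem:entropy}
Let $o$ be a point of any $H$-set and let $\pi$ be the law of $g_To$.
Then $\|\sqrt{s\pi}-\sqrt\pi\|_2^2\leq CR^{-2}\Ent(\pi)$ for all $s\in S$.
\end{lemma}

\begin{proof}
Since $\pi=R^{-2}\delta_o+\theta\,\mu*\pi$, concavity gives
$\Ent(\mu*\pi)-\Ent(\pi)\leq CR^{-2}\Ent(\pi)$.
The left side is the $\mu$-average of the relative entropies of the measures
$s\pi$ with respect to $\mu*\pi$.
These are at least $\|\sqrt{s\pi}-\sqrt{\mu*\pi}\|_2^2$.
Now use $1\in S$ and the triangle inequality.
\end{proof}

Put
\[
q(m):=\min\{q\geq1\mid\dep(x,\phi^qx)\geq m\text{ for some }x\in X\}.
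\]
Since $\phi$ has no periodic points, $q(m)\to\infty$.
In each column of a $\Z^2$-orbit, the points of depth at least $m$ are at
least $q(m)$ apart.
For a pair $o$ of distinct points, let $G_o(z)=R^2\PP(g_To=z)$ be the
expected number of visits to $z$ up to time $T$.
We have $G_o(z)=G_z(o)\leq G_z(z)$ and $(1-\theta\sP)G_o=\delta_o$.

\begin{lemma}\label{lem:Green}
Let $o$ be a pair of distinct points.
\begin{enumerate}
\item For $z\in B$ we have $G_o(z)\leq C\log R$, with $C$ independent of $o$.
The same bound holds for the expected number of visits to $z$ before leaving
a square of side at most $R$.
\item $\lim_{m\to\infty}\limsup_{R\to\infty}\PP(\dep(g_To)\geq m)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a function $F$ on the orbit of $o$, put
$\cE(F):=\langle F,(1-\sP)F\rangle$.
Define $\tilde F$ on $\Z^2$ by letting $\tilde F(z)$ be the value of $F$ at a
nearest point of $B$.
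By (B2), $\|\nabla\tilde F\|_2^2\leq C\cE(F)$ and
$\|\tilde F\|_p\leq C\|F\|_p$ for $p=1,2$.
We use the standard inequalities on $\Z^2$
\[
\|\tilde F\|_\infty^2\leq
C\log R\,\bigl(\|\nabla\tilde F\|_2^2+R^{-2}\|\tilde F\|_2^2\bigr),\qquad
\|\tilde F\|_2^2\leq C\|\tilde F\|_1\|\nabla\tilde F\|_2,
\]
the second being Nash's inequality.

(1)\:
For $F=G_z$ we have $F(z)=\theta\cE(F)+R^{-2}\|F\|_2^2$.
The first inequality gives $F(z)^2\leq CF(z)\log R$.
For the Green function of a square we have $F(z)=\cE(F)$, and
$\|\tilde F\|_2\leq CR\|\nabla\tilde F\|_2$ gives the same conclusion.

(2)\:
For a track $d$, let $\bar G(d)$ be the supremum of $G_o$ on $d\cap B$.
Let $n(t)$ be the number of tracks with $\bar G(d)>t$.
The function $F:=\min(G_o,t)$ satisfies $\|F\|_1\leq R^2$ and
$\theta\cE(F)\leq\theta\langle F,(1-\sP)G_o\rangle\leq t$.
On each of the $n(t)$ tracks, $\tilde F$ takes the value $t$ and tends to
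zero at infinity.
Summing the increments of $\tilde F^2$ along tracks and applying Nash's
inequality, we get
\[
n(t)t^2\leq C\|\tilde F\|_2\|\nabla\tilde F\|_2\leq CRt^{3/4}.
\]
Integration gives $\sum_d(\bar G(d)-t)_+\leq CRt^{-1/4}$.

If $z$ lies on the track $d$, then (B1) and reversibility give
$G_o(z)\leq\bar G(d)+G'(z)$, where $G'$ counts only the visits made before
the walk from $o$ reaches $B$.
This walk reaches $B$ almost surely, by recurrence on a line.
Hence $R^{-2}\sum_zG'(z)\to0$.
Sum the inequality over the points of depth at least $m$ in the square of
radius $LR$ about $o$, one column at a time.
The probability that $g_To$ is outside the square is at most $C/L^2$, by
Chebyshev's inequality.
We obtain
\[
\limsup_{R\to\infty}\PP(\dep(g_To)\geq m)
\leq C\bigl(L^2t/q(m)+Lt^{-1/4}+L^{-2}\bigr).
\]
Let $m$, $t$ and $L$ tend to infinity in this order.
\end{proof}

\section{Existence of an involution}\label{sec:involution}

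So far nothing prevents $H$ from being torsion-free.
This section is devoted to the following result.

\begin{proposition}\label{prop:involution}
In Setting~\ref{set:high}, $H$ contains an involution with a fixed point.
\end{proposition}

\emph{We assume throughout the section that there is no such involution.}
We will construct a random variable whose entropy is at least $cR\log R$ and
at most $CR\sqrt{\log R}$.

\begin{lemma}\label{lem:continuation}
There is a constant $A$ such that, for every $n$, no nontrivial element of
$S^n$ fixes an interval of $An$ points pointwise.
\end{lemma}

\begin{proof}
The constants $C$ in this proof do not depend on $A$.
Suppose that $g\in S^n$ is a counterexample for a large integer $A$.
We may assume that $g$ fixes $[-An,-1]$ pointwise and sends $0$ to $j\neq0$.
Then $0<j\leq rn$.
Since $g$ fixes $-j$ and moves $0$, the pair $(-j,0)$ has depth at most $Cn$,
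and so does $(0,j)$.
Conjugating by the word given in (B1), we obtain an element of $S^{Cn}$ which
fixes $J:=[-(A-C)n,-Cn]$ pointwise and sends $y_1$ to $y_2$, where
$(y_1,y_2)\in B$ and $|y_1|,|y_2|\leq Cn$.

The subshift has at least three words of length $2m_0+1$, and each occurs
with bounded gaps.
So there is $y_3\in J$ with $|y_3|\leq Cn$ and $(y_1,y_3),(y_2,y_3)\in B$.
By $3$-transitivity, the argument of (B2) applies to the clopen set of
triples all of whose pairs lie in $B$.
Hence every permutation of $y_1,y_2,y_3$ is induced by an element of $S^{Cn}$.
By conjugation, we can send any of the three points to any other while fixing
the third.
The elements used lie in $S^{Cn}$ and fix $J$ pointwise, after enlarging $C$.

Compose the moves $y_2\mapsto y_3$, $y_1\mapsto y_2$ and $y_3\mapsto y_1$, in
this order.
The product exchanges $y_1$ and $y_2$.
For large $A$, it fixes an interval longer than its range, and so preserves
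a half-line.
By Lemma~\ref{lem:fg} it has finite order, and this order is even.
One of its powers is an involution with a fixed point, a contradiction.
\end{proof}

Every infinite subshift contains an asymptotic pair.
Choose $x,y\in X$ with $x_{-m_0}\neq y_{-m_0}$ and $x_i=y_i$ for all $i>-m_0$,
and put $p_i:=(\phi^ix,\phi^iy)$.
We call $\{p_i\mid i\geq1\}$ the \emph{ray}, and $i$ the \emph{height} of $p_i$.
The ray is disjoint from $B$, so on it the height moves like a single point
of the line of $x$.
The walk can enter or leave the ray only through the finite set
$B_0:=\{p_i\mid-r<i\leq0\}\subset B$.
Put
\begin{gather*}
\Delta:=\{p_i\mid i\geq R\},\qquad\eta:=g_T^{-1}\Delta,\qquad
f_i:=\PP(p_i\in\eta),\\
\alpha:=\lceil\log R\rceil,\qquad\beta:=\lceil R^{1/60}\rceil,\qquad
W:=\sum_{i=\alpha}^\beta i^{-1}1_\eta(p_i).
\end{gather*}
By symmetry of $\mu$, the random set $\eta$ has the same law $\pi$ as
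$g_T\Delta$.

By Lemma~\ref{lem:Green} (1), the expected number of visits to $B_0$ up to
time $T$ is at most $C\log R$.
By (W1), each visit is followed by a climb along the ray to height $L$ with
probability at most $C/L$.
Hence, for $1\leq i\leq L$,
\begin{equation}\label{eq:climb}
\PP(\text{$p_i$ reaches height at least $L$ by time $T$})\leq C(i+\log R)/L.
\end{equation}

\begin{lemma}\label{lem:information}
We have $ci/R\leq f_i\leq Ci/R$ for $\alpha\leq i\leq\beta$, and
\[
\Ent(\eta)\cdot\E W^2\geq c\log^2R.
\]
\end{lemma}

\begin{proof}
The upper bound on $f_i$ follows from \eqref{eq:climb}.
By (W1), $p_i$ reaches height $2R$ without leaving the ray with probability
at least $ci/R$.
Conditionally on this, the expected time taken is at most $CR^2$ by (W2).
By Jensen's inequality, this time is at most $T$ with conditional probability
at least $c$.
The remaining time then has the law of $T$, and with probability at least $c$
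the height changes by less than $R$ during it.
This gives the lower bound.

Partial summation now yields
\begin{equation}\label{eq:gradient}
\sum_{i=\alpha}^{\beta-1}\frac{f_{i+1}-f_i}{i}
\geq\sum_{i=\alpha+1}^{\beta-1}\frac{f_i}{i(i-1)}-\frac{f_\alpha}{\alpha}
\geq\frac{c\log R}{R}.
\end{equation}
Partition the integers in $[\alpha,\beta)$ into sets $I_s$, $s\in S$, such
that $sp_i=p_{i+1}$ for $i\in I_s$.
Put $W_s(\eta):=\sum_{i\in I_s}i^{-1}1_\eta(p_i)$.
The left side of \eqref{eq:gradient} equals
$\sum_s\E(W_s(s^{-1}\eta)-W_s(\eta))$.
Both $W_s(\eta)$ and $W_s(s^{-1}\eta)$ are at most $2W$.
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:entropy}, each term is
at most
\[
4\,\|\sqrt{s^{-1}\pi}-\sqrt\pi\|_2\,(\E W^2)^{1/2}
\leq CR^{-1}(\Ent(\eta)\cdot\E W^2)^{1/2}.\qedhere
\]
\end{proof}

A crude bound on $\E W^2$ already limits the periodic words of $X$.

\begin{lemma}\label{lem:period}
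For all large $m$, we have $q(m)\geq m^{1/3}$.
\end{lemma}

\begin{proof}
Since $W\leq C\log R$ and $\E W\leq C\beta/R$, Lemma~\ref{lem:information}
gives $\Ent(\eta)\geq cR^{59/60}$.
Put $q:=q(m)$, and take $w\in X$ with $\dep(w,\phi^qw)\geq m$.
Let $n:=\lfloor cm\rfloor$ with $c$ small.
For $g\in S^n$, the function $n_g$ has period $q$ on the interval $[0,2An]$
in the line of $w$.
By Lemma~\ref{lem:continuation}, its values there determine $g$.
Thus $\#S^n\leq(2rn+1)^q$.
With $R:=\lfloor\sqrt n\rfloor$, we obtain
\[
cm^{59/120}\leq\Ent(\eta)\leq\Ent(T)+\E(1+T/n)\log\#S^n\leq Cq\log m.\qedhere
\]
\end{proof}

To estimate $\E W^2$ sharply, we show that two points rarely climb together.
The vanishing of the index is essential here.

\begin{lemma}\label{lem:twopoints}
Start the walk at two distinct points of a line, both in $[1,\beta^2]$.
The probability that both remain positive until each has reached $[R,\infty)$
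is at most $CR^{-61/60}\log^2R$.
\end{lemma}

\begin{proof}
Let $o$ be the starting pair and let $\tau$ be the exit time from $[1,R)^2$.
Let $G(z)$ be the expected number of visits to $z\in\Z^2$ before $\tau$.
Normalize $u$ so that $c(i+r)\leq u(i)\leq C(i+r)$ for $i>-r$, and let
$u_1,u_2$ be its values at the two points at time $\tau$.
At that time, if both points are positive, one is in $[R,\infty)$.
Applying (W1) to the other, we see that the probability in question is at
most $CR^{-2}\E(u_1u_2)$.

Put $e:=(0,1)$.
By Lemma~\ref{lem:harmonic} (3), the sums of $a_{12}$ over intervals of a
column are bounded.
Optional stopping and partial summation give
\begin{equation}\label{eq:variation}
\E(u_1u_2)=u(o_1)u(o_2)+\sum_zG(z)a_{12}(z)
\leq C\beta^4+C\sum_z|G(z+e)-G(z)|.
\end{equation}
It suffices to bound the last sum by $CR^{59/60}\log^2R$.
Put $\ell:=\lceil R^{1/4}\rceil$.

We first treat the terms where both $z$ and $z+e$ have depth less than $\ell$.
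Pairing the equation $(1-\sP)G=\delta_o$ on the square with $\log(1+R^2G)$ gives
\[
\sum_{z,s}\mu(s)\frac{(G(sz)-G(z))^2}{R^{-2}+G(z)+G(sz)}\leq C\log R.
\]
Only $O(R^2)$ terms are nonzero, and $\sum_zG(z)\leq C\beta^2R$ by (W2).
The Cauchy--Schwarz inequality yields
$\sum_{z,s}|G(sz)-G(z)|\leq C\beta(R\log R)^{1/2}$.
By (B1) and (B2), the points $z$ and $z+e$ are joined by a simple path of at
most $C\ell$ steps from $S$, at bounded distance from the track of $z$.
Each edge lies on at most $C\ell$ of these paths.
So these terms contribute at most $C\ell\beta(R\log R)^{1/2}$.

For the other terms we use pointwise bounds.
By (W1) and Lemma~\ref{lem:Green} (1),
\[
G(i,j)\leq C\beta^2\log R/\max(i,j)\qquad\text{for }(i,j)\in B,\ i,j\geq1.
\]
The function $G$ vanishes on the diagonal $i=j$, and the points with
$|i-j|=1$ belong to $B$.
So the terms involving a diagonal point contribute at most $C\beta^2\log^2R$.
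Next, for all $i\neq j$ we have
\[
G(i,j)\leq C\beta^4\log R/|i-j|.
\]
On the track of $o$, this follows from (W3).
On any other track, (B1) and reversibility show that $G$ is bounded by its
supremum over the points of $B$ on that track.
In each column the points of depth at least $\ell$, which include the
diagonal point, are at least $q(\ell)\geq R^{1/12}$ apart.
Hence the remaining terms contribute at most
$C\beta^4R^{11/12}\log^2R\leq CR^{59/60}\log^2R$.
\end{proof}

\begin{lemma}\label{lem:lower}
We have $\Ent(\eta)\geq cR\log R$.
\end{lemma}

\begin{proof}
We claim that for $\alpha\leq i<j\leq\beta$,
\begin{equation}\label{eq:both}
\PP(p_i\in\eta,\ p_j\in\eta)\leq CR^{-61/60}\log^3R.
\end{equation}
If neither pair visits $B_0$ by time $T$, Lemma~\ref{lem:twopoints} applies.
Otherwise let $t<T$ be the last time at which one of them is in $B_0$.
Both stay on the ray from time $t+1$ to time $T$, and both end in $\Delta$.

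Suppose first that both heights at time $t+1$ are at most $\beta^2$.
Take a union bound over all visits to $B_0$, whose expected number is at most
$C\log R$.
By Lemma~\ref{lem:twopoints}, this case has probability at most
$CR^{-61/60}\log^3R$.

In the remaining case, one pair first reaches height $\beta^2-r$, and
afterwards the other visits $B_0$ and climbs to height $R$.
The first event has probability at most $C/\beta$ by \eqref{eq:climb}.
Given the first, the second has probability at most $CR^{-1}\log R$, by the
strong Markov property, Lemma~\ref{lem:Green} (1) and (W1).
This proves \eqref{eq:both}.

It follows that
$\E W^2\leq\sum_{i=\alpha}^\beta i^{-2}f_i+CR^{-61/60}\log^5R\leq CR^{-1}\log R$.
Now apply Lemma~\ref{lem:information}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:involution}]
Fix $n\geq1$, and put $D:=\lceil C\sqrt{n\log(n+R)}\rceil$ and $N:=R+D$.
Call the first $n$ steps of the walk \emph{good} if every point of
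$[-N-rn,N+rn]$, in the lines of $x$ and $y$, stays within distance $D$ of its
starting position.
By Azuma's inequality, we can choose $C$ so that this fails with probability
at most $1/n$.

Suppose that the steps are good, and put $g:=g_n$.
Record the point $gx$ and the images under $g$ of the four half-lines
$(-\infty,-N)$ and $(N,\infty)$ in the two lines.
These images differ from the half-lines only within distance $D$ of the
endpoints, so there are at most $C^N$ possible records.
The pairs $p_i$ with $i>N$ never leave the ray.
Hence $g\Delta$ is determined by the record and by the restriction of $g$ to
the union $\Sigma$ of the two intervals $[-N,N]$.

If $g$ and $g'$ have the same record, then $g^{-1}g'$ belongs to the subgroup
of $H_x$ preserving each of the four half-lines.
This subgroup is locally finite by Lemma~\ref{lem:fg}, and it has no involution.
It therefore induces a group of odd order on $\Sigma$.
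A group of odd order is solvable \cite{FT}, and a solvable permutation group
of degree $d$ has order at most $24^{(d-1)/3}$ \cite{Di}.
Thus $g\Delta$ takes at most $C^N$ values on the good event.

The complementary event contributes at most $\log2+n^{-1}\log\#S^n\leq C$ to
the entropy.
So $\Ent(g_n\Delta)\leq CN$, and
\[
\Ent(\eta)\leq\Ent(T)+CR+C\,\E\sqrt{T\log(T+R)}\leq CR\sqrt{\log R}.
\]
This contradicts Lemma~\ref{lem:lower} for large $R$.
\end{proof}

\section{Local alternating groups}\label{sec:local}

We keep Setting~\ref{set:high} and show that $H$ contains $\sD$.
We first conjugate the involution by an element chosen according to an
invariant mean.
The mean must separate nearby points of a line, under both $h$ and $h^{-1}$.
For a mean $m$ on $H$, we write $m_h$ for averaging over the variable $h$.

\begin{lemma}\label{lem:mean}
Let $\nu\in M(\phi)$.
There is a two-sided invariant mean $m$ on $H$ such that, for every $i\neq0$,
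every clopen $U\subset X$ and either sign, the measure on $X^2$ given by
\[
F\longmapsto m_h\int_UF(h^{\pm1}x,h^{\pm1}\phi^ix)\,d\nu(x)
\]
is split.
\end{lemma}

\begin{proof}
The means for which all these measures are split form a compact convex set.
It is invariant under left and right translations.
Indeed, for $k\in H$ we can divide $U$ into clopen pieces on which
$k\phi^ix=\phi^jkx$ with $j$ constant, and $H$ preserves $\nu$ and all split
measures.
Since $H\times H$ is amenable, it suffices to show that the set is nonempty.

Take a limit point of the laws of $g_T$ as $R\to\infty$.
These laws are symmetric, so the sign does not matter.
For a pair $o$ we have $\Ent(g_To)\leq C\log R$, and so the resulting measures
on $X^2$ are $H$-invariant by Lemma~\ref{lem:entropy}.
They vanish on the diagonal by Lemma~\ref{lem:Green} (2) and Fatou's lemma.
Hence they are split by Lemma~\ref{lem:measure}.
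\end{proof}

\begin{proposition}\label{prop:small}
For every $\nu\in M(\phi)$ and $\ep>0$, there is $g\in H\setminus\{1\}$ with
$\nu(\supp g)<\ep$.
\end{proposition}

\begin{proof}
Let $\sigma\in H$ be an involution with a fixed point.
Let $\hat\sigma\in\sF$ agree with $\sigma$ on $\supp\sigma$ and with the first
return map of $\phi$ on $\Fix\sigma$.
Then $\hat\sigma$ has no fixed point.
For $h\in H$ and $x\in X$, define
\[
y_0:=x,\qquad y_{n,i}:=h^{(-1)^n}\phi^i\hat\sigma y_n,\qquad y_{n+1}:=y_{n,0}
\qquad(n\geq0,\ i\in\Z).
\]
Let $m$ be as in Lemma~\ref{lem:mean}.
Applying $m_h\int\cdots d\nu(x)$ to continuous functions of these variables
defines their joint law, a Borel probability measure on a countable power of $X$.

We claim that the conditional law of $y_{n+1}$ given the past
$(y_0,\dots,y_n)$ almost surely belongs to $M(\phi)$.
By induction, $y_0,\dots,y_n$ almost surely lie on distinct lines.
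We treat even $n$; for odd $n$ one exchanges the roles of $h$ and $h^{-1}$.
The past records $x$ and the restriction of $h$ to a bijection
\[
\Phi:=\{\hat\sigma y_0,y_2,\hat\sigma y_2,\dots,y_n\}\longrightarrow
\Phi':=\{y_1,\hat\sigma y_1,y_3,\dots,\hat\sigma y_{n-1}\},
\]
both sets being empty when $n=0$.
Almost surely $\hat\sigma y_n\notin\Phi$.

Fix $k,k'\in H$ and $i\in\Z$.
Consider the clopen set of pasts for which $k\in H_\Phi$, $k'\in H_{\Phi'}$
and $k\hat\sigma y_n=\phi^i\hat\sigma y_n$.
The past of $(h,x)$ lies in this set if and only if the past of $(k'hk,x)$
does, and then the two pasts coincide.
In that case the substitution replaces $y_{n+1}$ by $k'y_{n,i}$.
By invariance of $m$, these two variables have the same conditional law on
this set.
Since $H$ is countable and highly transitive, the conditional law of $y_{n+1}$
is almost surely $H_{\Phi'}$-invariant, and it is also the conditional law of
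$y_{n,i}$ for all but finitely many $i$.

For fixed $h$, the map $x\mapsto\phi^i\hat\sigma y_n$ preserves $\nu$.
So for $i\neq j$, the law of $(y_{n,i},y_{n,j})$ is split by
Lemma~\ref{lem:mean}, and $y_{n,i}\neq y_{n,j}$ almost surely.
The common conditional law therefore has no atoms.
Lemma~\ref{lem:measure}, applied to $X\setminus\Phi'$, proves the claim.

Let $\delta>0$ be a lower bound for the measures of $\Fix\sigma$ and
$\supp\sigma$ over $M(\phi)$.
Put $\sigma':=h^{-1}\sigma h$.
If one of $y_1,\dots,y_L$ lies in $\Fix\sigma$, then the alternating path
$x,\sigma x,\sigma'\sigma x,\dots$ reaches within $L$ steps a point fixed by
the next involution.
By the claim, this fails with probability at most $(1-\delta)^L$.
The same holds with $\sigma'x$ in place of $x$.
If both paths stop, the $\langle\sigma,\sigma'\rangle$-orbit of $x$ has at
most $2L+2$ points.
With $N:=(2L+2)!$ and $t_h:=(\sigma'\sigma)^N$, we obtain
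\[
m_h\,\nu(\supp t_h)\leq2(1-\delta)^L.
\]

On the other hand, the claim shows that almost surely there is an even $n$
with $y_n,\dots,y_{n+2N-1}\in\supp\sigma$ and $y_{n+2N}\neq y_n$.
This implies $t_hy_n\neq y_n$.
The event is open, so it contains a clopen event of probability at least $3/4$.
Hence $m\{h\mid t_h\neq1\}\geq3/4$.
Some $t_h\neq1$ therefore satisfies $\nu(\supp t_h)\leq4(1-\delta)^L$.
\end{proof}

A \emph{random element} of a group will always take finitely many values.

\begin{corollary}\label{cor:small}
Let $\Omega$ consist of five points of a line.
Every permutation of $\Omega$ is induced by all values of some random element
$g$ of $H$ such that $\E\,\nu(\supp g)<1/8$ for all $\nu\in M(\phi)$.
\end{corollary}

\begin{proof}
The functions $\nu\mapsto\nu(\supp g)$ are continuous and affine.
By Proposition~\ref{prop:small} and the minimax theorem, there is a random
element $g$ with nontrivial values such that $\E\,\nu(\supp g)<1/16$ for all $\nu$.
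Each value moves infinitely many points of the line.
Fix five further points $\Omega'$ of the line.
By $10$-transitivity, any bijection $\Omega\to\Omega'$ or $\Omega'\to\Omega$
is induced by a conjugate of that value.
Replace each value by a suitable product of two conjugates.
\end{proof}

The next lemma replaces a small support by an empty one.
Commutators reduce the support much faster than they increase the range.
This eventually produces an invariant half-line, after which everything takes
place in a finite group.

\begin{lemma}\label{lem:exact}
Let $K\subset\sF$ be a subgroup preserving a nonempty clopen set $Z$.
Let $\chi:K\to\sA_5$ be a homomorphism whose kernel acts transitively on the
intersection of $Z$ with each line.
Suppose that every $\gamma\in\sA_5$ has a random preimage $g$ with
$\E\,\nu(Z\cap\supp g)<\nu(Z)/4$ for all $\nu\in M(\phi)$.
Then every $\gamma\in\sA_5$ has a preimage fixing $Z$ pointwise.
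\end{lemma}

\begin{proof}
Average the point masses at points of $Z$ over F\o lner sets of $\Ker\chi$.
By Lemma~\ref{lem:measure}, all limit measures are normalized restrictions of
elements of $M(\phi)$.
After conjugation by a uniform element of a sufficiently invariant finite set,
we may therefore assume that $\PP(gz\neq z)\leq1/4$ for all $z\in Z$.

Suppose that $g$ and $g'$ are independent, and that each moves any given point
of $Z$ with probability at most $p$.
With $Y:=\supp g\cap\supp g'$, the support of $gg'g^{-1}g'^{-1}$ lies in
$Y\cup gY\cup g'Y$.
Conditioning on one of the two elements shows that the commutator moves a given
point of $Z$ with probability at most $3p^2$.
Every element of $\sA_5$ is a commutator.
After $n$ rounds, every $\gamma$ thus has a random preimage of range at most
$C4^n$ which moves each point of $Z$ with probability at most $(3/4)^{2^n}$.

Fix an interval $J$ of $\lceil C4^n\rceil$ points.
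For large $n$, each of these random preimages fixes $J\cap Z$ pointwise with
probability at least $1/2$.
Condition on this event.
Each point of $Z$ is still moved with probability at most $1/4$.
Restrict all remaining values to $Z$ and extend them by the identity.
They preserve a common half-line, and so generate a finite group by
Lemma~\ref{lem:fg}.
Now continue to take commutators.
The restrictions to $Z$ stay in this finite group, while the probability of
moving any given point tends to zero.
Eventually the restriction is trivial with positive probability.
\end{proof}

\begin{proposition}\label{prop:contain}
In Setting~\ref{set:high}, $H$ contains $\sD$.
\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:exact} twice.
Let $\Omega$ consist of five points of a line.
Let $U$ be a clopen neighborhood of $\Omega$ with $\nu(U)<1/2$ for all
$\nu\in M(\phi)$.
By $6$-transitivity and compactness, the first return map of $X\setminus U$ is
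pieced together from finitely many elements of $H_\Omega$.
Let $K$ be generated by these and by the values of the random elements which
Corollary~\ref{cor:small} assigns to the even permutations of $\Omega$.
Let $\chi:K\to\sA_5$ be the action on $\Omega$.

The set $Z:=K(X\setminus U)$ meets each line in one $K$-orbit, and it is clopen
by Lemma~\ref{lem:fg} (3).
The orbits of $\Ker\chi$ in this $K$-orbit are permuted transitively by $K$.
One of them has lower density greater than $1/2$, so there is only one.
By Lemma~\ref{lem:exact}, every even permutation of $\Omega$ is induced by an
element of $H$ supported in $U$.
Since $U$ can be arbitrarily small, we conclude that, for every clopen set,
the elements of $H$ supported in it act transitively on its intersection with
each line.

Now let $\mathbf u$ be a multisection of degree five.
Let $x\in U_0$, and let $\Omega$ be the $\sA(\mathbf u)$-orbit of $x$.
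Take the random elements of Corollary~\ref{cor:small} for the even permutations
of $\Omega$.
Choose a clopen neighborhood $P\subset U_0$ of $x$ so small that each of their
values agrees on $\supp(\mathbf u|P)$ with an element of $\sA(\mathbf u)$, and
that $\nu(\supp(\mathbf u|P))<1/2$ for all $\nu\in M(\phi)$.

For a nonempty clopen $P'\subset P$, put $Z:=X\setminus\supp(\mathbf u|P')$.
Let $K$ consist of the elements of $H$ that agree outside $Z$ with an element
of $\sA(\mathbf u|P')$, and let $\chi:K\to\sA_5$ be the resulting homomorphism.
Its kernel has the required transitivity by the previous paragraph.
Lemma~\ref{lem:exact} gives $\sA(\mathbf u|P')\subset H$.
We can partition $U_0$ into finitely many such sets $P'$, and so
$\sA(\mathbf u)\subset H$.
These groups generate $\sD$.
\end{proof}

\section{Maximal subgroups}\label{sec:maximal}

We now assemble the results of the preceding sections.

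\begin{proof}[Proof of Theorem~\ref{intro:Jordan}]
(1)$\implies$(2)\:
Every $3$-cycle of points on a line is induced by an element of $\sD$ supported
in an arbitrarily small neighborhood of these points.

(2)$\implies$(3)\:
Nontrivial normal subgroups of $H$ are transitive, by primitivity on each line.
Every pair of distinct points has a dense orbit, so closed invariant
equivalence relations are trivial.

(3)$\implies$(1)\:
Put $N:=H\cap\Ker I$.
The cyclic group $H/N$ permutes the $N$-orbits in a line transitively.
If there were more than one, some finite index subgroup of $H$ would not be
transitive.
So $N$ is transitive, and contains a finitely generated transitive subgroup.
The latter has only finitely many subgroups of each finite index.
Hence a line has only finitely many $N$-invariant partitions with a given
finite number of classes.
These are permuted by $H$, so a finite index subgroup of $H$ preserves all
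their classes.
By (3), each such partition has just one class.
Thus $N$ satisfies Setting~\ref{set:transitive}.

The relation which Proposition~\ref{prop:relation} associates with $N$ is
$H$-invariant, because $H$ normalizes $N$.
By (3) it is the diagonal, and so $N$ is $2$-transitive.
Propositions~\ref{prop:high} and \ref{prop:contain} give $\sD\subset N$.
\end{proof}

Since $\cG$ is principal, a subgroupoid $\cK$ is determined by its orbits.
Suppose that $\cK$ is minimal.
Using $3$-cycles, one sees that $\sD(\cK)$ has the same orbits as $\cK$.
Hence an element of $\sF$ normalizes $\sD(\cK)$ if and only if it permutes these
orbits, and we then say that it normalizes $\cK$.
If $\cK\neq\cG$, the $2$-transitive group $\sD$ does not normalize $\cK$.
The proof of (1) below is that of \cite[Proposition 5.5]{Ma26a}.

\begin{lemma}\label{lem:subgroupoid}
Let $\cK$ and $\cK'$ be minimal subgroupoids of $\cG$.
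\begin{enumerate}
\item $\sD(\cK)$ is topologically primitive.
\item If $\sD(\cK)$ normalizes $\cK'$, then $\cK\subset\cK'$.
\item $\cK$ is either AF or the groupoid of a minimal homeomorphism in $\sF$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1)\:
Suppose that a class of an invariant partition into closed sets contains
distinct points $x$ and $y$.
The $3$-cycles in $\sD(\cK)$ which fix $y$ move $x$ to a dense set of points.
So the class is $X$.

(2)\:
Every nonunit arrow of $\cK$ is realized by a $3$-cycle in $\sD(\cK)$ with a
nonempty open set of fixed points.
This set meets every $\cK'$-orbit, so the $3$-cycle preserves each $\cK'$-orbit.

(3)\:
If $\sF(\cK)$ is locally finite, $\cK$ is an increasing union of compact open
principal subgroupoids, and so is AF.
Otherwise the union of the sets $X_K$, over finitely generated
$K\subset\sF(\cK)$, is nonempty, open and $\cK$-invariant.
By minimality and compactness, $X_K=X$ for some $K$.
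Choose such a $K$ with the least number of orbits per line.
Its orbits are then those of $\cK$.
By Lemma~\ref{lem:fg}, the map sending each point to the next point of its
$K$-orbit belongs to $\sF$, and it has the same orbits.
\end{proof}

\begin{proposition}\label{prop:normalize}
Suppose that $H\subset\sF$ acts minimally, preserves no nontrivial closed
equivalence relation, and does not contain $\sD$.
Then $H$ normalizes a minimal subgroupoid $\cK\subsetneq\cG$.
\end{proposition}

\begin{proof}
By Theorem~\ref{intro:Jordan}, some normal subgroup $N$ of finite index in $H$
is not transitive.
Its orbits define a proper open subgroupoid $\cK$ normalized by $H$.
The $H$-translates of a minimal closed $N$-invariant set form a finite
$H$-invariant partition of $X$ into closed sets.
This partition has only one class, so $\cK$ is minimal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:maximal}]
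The group $\sD$ preserves no nonempty proper closed set and no nontrivial
closed equivalence relation.
If $M$ preserves one of these, it equals its stabilizer by maximality.
This gives (1) when $M$ is not minimal, and (2) when $M$ is minimal and
preserves such a relation.
In the remaining case, Proposition~\ref{prop:normalize} gives
$M\subset\Nor(\Gamma,\sD(\cK))\subsetneq\Gamma$, and the first inclusion is an
equality.
A group of this form contains $\sD(\cK)$.
Lemma~\ref{lem:subgroupoid} now gives topological primitivity, the uniqueness
of $\cK$ and its description.
In particular, the three cases exclude one another.
\end{proof}

Finally, we characterize the subgroupoids that occur for the simple group $\sD$.
Following \cite{Ma26a}, a proper subgroupoid is prime if no subgroupoid lies
strictly between it and $\cG$.

\begin{corollary}\label{cor:primitive}
The topologically primitive maximal subgroups of $\sD$ are exactly the groups
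$M=\Nor(\sD,\sD(\cK))$, where $\cK\subsetneq\cG$ is minimal and $M$ normalizes
no subgroupoid strictly between $\cK$ and $\cG$.
In particular, every prime minimal subgroupoid gives a maximal subgroup of $\sD$.
\end{corollary}

\begin{proof}
A topologically primitive maximal subgroup has the form
$M=\Nor(\sD,\sD(\cK))$ by Theorem~\ref{intro:maximal}.
If it normalizes $\cK'$ with $\cK\subset\cK'\subsetneq\cG$, then
$M=\Nor(\sD,\sD(\cK'))$, and $\cK'=\cK$ by uniqueness.

Conversely, let $\cK$ satisfy the condition, and let $H$ be a group with
$M\subset H\subsetneq\sD$.
Since $H$ contains $\sD(\cK)$, it is topologically primitive.
By Proposition~\ref{prop:normalize}, it normalizes a minimal subgroupoid
$\cK'\subsetneq\cG$.
Lemma~\ref{lem:subgroupoid} (2) gives $\cK\subset\cK'$.
Hence $\cK'=\cK$ and $H=M$.
\end{proof}

\end{document}
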